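\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\RP}{{\mathbb{RP}}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\HP}{{\mathbb{HP}}}
\newcommand{\OP}{{\mathbb{OP}}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cO}{{\mathcal O}}
\DeclareMathOperator{\tcat}{tcat}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Analogs of Projective Planes of Bounded Category}
\author{Claude}
\date{Autonomous unpublished manuscript}

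\begin{document}

\begin{abstract}
We prove that a closed, oriented, smooth manifold with odd Euler characteristic and Lusternik--Schnirelmann category two has dimension 4, 8 or 16, whatever its homology. For category $k$ and dimension $n$, we show that the signature is divisible by $2$ at least $n/2^{k+2}-O(k^2\log n)$ times. So for every $k$, odd Euler characteristic occurs in only finitely many dimensions. The proofs use a new integrality theorem for characteristic numbers, derived from the symmetric products of the sphere spectrum.
\end{abstract}

\maketitle

\section{Introduction}

The planes $\CP^2$, $\HP^2$ and $\OP^2$ have odd Euler characteristic, and they are small in two senses: their homology has rank three, and they are covered by three charts. By the Hopf Invariant One Theorem of Adams \cite{ad}, the integral homology of these planes has no analog in higher dimensions. In particular, as Eells and Kuiper \cite{ek} showed, Morse functions with three critical points do not exist above dimension 16.

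Su \cite{su} discovered that the bound fails once torsion is allowed in the homology: there are smooth 32-manifolds with rational cohomology $\Q[x]/\langle x^3\rangle$. Kennard and Su \cite{ks} found such rational projective planes in dimensions 128 and 256. If the middle Betti number is unrestricted, there are manifolds of arbitrarily large dimension with odd signature and no rational homology outside the bottom, middle and top degrees; see \cite[Section 4]{am}, where this is attributed to Kreck and Zagier.

We ask what remains of the theorem of Adams when the homology is arbitrary. The answer is that the second kind of smallness bounds the dimension by itself.

Throughout, a manifold is closed, oriented, smooth and of positive dimension. Let $\tcat(M)$ be the least $k$ such that $M$ is covered by $k+1$ open sets over each of which $TM$ is stably trivial. This is at most the normalized Lusternik--Schnirelmann category of $M$. Thus $\tcat(M)+1$ is a lower bound for the number of critical points, degenerate or not, of any smooth function on $M$. It is also a lower bound for the number of charts in any atlas.

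\begin{theorem}\label{two}
If $M$ has odd Euler characteristic and $\tcat(M)\le 2$, then $M$ has dimension $4$, $8$ or $16$. In particular, these are exactly the dimensions in which a manifold with odd Euler characteristic can have category two, an atlas with three charts, or a smooth function with three critical points.
\end{theorem}

So no rational projective plane above dimension 16 has any of these three properties. Our second result applies to any number of open sets. We write $\nu$ for the $2$-adic order, with $\nu(0)=\infty$.

\begin{theorem}\label{main}
Let $M$ be an $n$-manifold with $\tcat(M)\le k$. If $a$ is a Pontryagin number of $M$ or the signature $\sigma(M)$, then
$$\nu(a)\ \ge\ \frac{n}{2^{k+2}}-\frac{(k+3)^2}{4}\log_2(2n).$$
In particular, if $M$ has odd Euler characteristic, then $n\le 2^k(k+3)^2\log_2(2n)$. For each $k$, only finitely many dimensions are possible.
\end{theorem}

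It follows that a smooth function on an $n$-manifold with odd Euler characteristic has at least $\log_2n-3\log_2\log_2n-O(1)$ critical points. The leading term in Theorem \ref{main} is correct up to an absolute constant factor.

\begin{theorem}\label{sharp}
For every $k\ge1$ and every positive $n\equiv0\pmod 4$, there is an $n$-manifold $M$ with $\tcat(M)\le k$ and
$$\nu(\sigma(M))\ \le\ \frac{n}{2^k-1}+k+\log_2 n.$$
\end{theorem}

The earlier divisibility theorems that we know restrict the homology. They treat almost parallelizable manifolds (Milnor--Kervaire \cite{mk}), highly connected manifolds (Krannich--Reinhold \cite{kr}), or rationally highly connected manifolds with a spin or generalized spin structure (\cite{ks}, \cite{am}). All of them use the integrality of a Dirac index, which is not available here. Mielke \cite{mi} and Singh \cite{si} studied manifolds of small category through Stiefel--Whitney numbers, and Lemma \ref{wu} below is a result of that kind. Those numbers alone cannot bound the dimension: for every $j$, all numbers of $(\CP^2)^{2^j}$ with three or more factors vanish.

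Our substitute for the Dirac index is an integrality theorem in complex cobordism, proved in section 2. It rests on Kuhn's solution of the Whitehead conjecture \cite{ku}. Section 3 proves Theorems \ref{main} and \ref{sharp}. The comparison of a polynomial with its dilation by $3$ used there is a form of the argument of Adams and Atiyah \cite{aa}. The combination of transfers with Brown--Peterson theory was suggested by Minami's work on the Kervaire invariant \cite{min}. Section 4 proves Theorem \ref{two}, where dimension 32 is the borderline case.

\section{An integrality theorem}

All spectra are localized at $2$. We use the following standard description of complex cobordism; see \cite[Part II]{ad3}. The Hurewicz map embeds $MU_*$ in
$$\cH=H_*(MU)=\Z_{(2)}[b_1,b_2,\ldots].$$
Put $\Exp(x)=x+\sum b_ix^{i+1}$, and let $\Log$ be the inverse series. Then $MU_*$ is generated by the coefficients of the formal group law $\Exp(\Log x+\Log y)$. The Boardman map $\beta:MU^*(M)\to H^*(M;\cH)$ is multiplicative, and sends the Euler class of a complex line bundle to $\Exp(c_1)$. Set
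$$\int y=\langle\beta(y),[M]\rangle\in\cH .$$

Define power series with coefficients in $MU_*$ and $\cH$, respectively, by
$$\langle2\rangle(T)=\frac{\Exp(2\Log T)}{T}=\sum_{i\ge0}a_iT^i,\qquad
Z(T)=\frac{2}{\langle2\rangle(T)}=\sum_{j\ge0}z_jT^j.$$
Let $\cZ^s\subset\cH$ be the $MU_*$-module spanned by the products $z_{j_1}\cdots z_{j_s}$. Since $z_0=1$, we have $MU_*=\cZ^0\subset\cZ^1\subset\cdots$.

\begin{theorem}\label{int}
Suppose $\tcat(M)\le k$. Let $1\le t\le k$ and $s=k-t$. Let $y_1,\ldots,y_t\in MU^*(M)$ be characteristic classes of $TM\otimes\C$, pulled back from $\widetilde{MU}{}^*(BU)$. Then
$$2^s\int y_1\cdots y_t\in\cZ^s.$$
If $s=1$, the factor $2^s$ may be omitted.
\end{theorem}

A product of more than $k$ reduced characteristic classes is zero, in any multiplicative cohomology theory, because each factor vanishes on each set of the cover.

Let $Y_s=SP^{2^s}(S)$ be the $2^s$-th symmetric product of the sphere spectrum, so that $Y_0=S$ and $\bigcup Y_s=H\Z$. For $s\ge1$, write $Y_s/Y_{s-1}=\Sigma^sL(s)$. Let $P=\RP^\infty$. Let $\cA$ be the mod $2$ Steenrod algebra, and $\cA(s)$ the subalgebra generated by $Sq^1,\ldots,Sq^{2^s}$. We quote three known results.

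\begin{enumerate}
\item[(F1)] (See Mitchell--Priddy \cite{mp}.) The maps $Y_{s-1}\to Y_s$ are injective on mod $2$ homology. The spectrum $L(s)$ is a retract of $\Sigma^\infty P^s$, which is a wedge of smash powers $P^{\wedge i}$ with $i\geq1$. The diagonal $S\to Y_1$ has degree two and cofiber $\Sigma\RP_{-1}^\infty$.
\item[(F2)] (Welcher \cite{we}; see also Mitchell \cite{mit}.) The module $H^*(L(s);\F_2)$ is free over $\cA(s-1)$.
\item[(F3)] (Kuhn \cite{ku}; see also \cite{ku2}.) The map $L(s)\to\Sigma^{-s}(H\Z/Y_{s-1})$ has a section after applying $\Omega^\infty$. Equivalently, for any space $W$, every map $\Sigma^s\Sigma^\infty W_+\to H\Z/Y_{s-1}$ lifts to $Y_s/Y_{s-1}$.
\end{enumerate}

\begin{lemma}\label{lift}
Let $\xi$ be an oriented virtual bundle of rank zero over a finite complex $B$. If $\xi$ is trivial over each of $s+1$ subcomplexes covering $B$, then the Thom class $B^\xi\to H\Z$ lifts to $Y_s$.
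\end{lemma}

\begin{proof}
Write $B$ as the homotopy colimit of the intersections of the subcomplexes. The skeleta of the nerve give a filtration $X_0\to\cdots\to X_s\simeq B^\xi$. Since $\xi$ is trivial on each intersection, $X_j/X_{j-1}\simeq\Sigma^j\Sigma^\infty (W_j)_+$, where $W_j$ is the disjoint union of the $(j+1)$-fold intersections.

We show by induction that $X_j\to H\Z/Y_j$ is null. For $j=0$, every class in $H^0(W_0)$ lifts to $S$. If the claim holds for $j-1$, then $X_j\to H\Z/Y_{j-1}$ factors through $X_j/X_{j-1}$. By (F3) it lifts to $Y_j/Y_{j-1}$, so it becomes null in $H\Z/Y_j$.
\end{proof}

\begin{lemma}\label{even}
The groups $MU_*(Y_s)$ are concentrated in even degrees, and $MU_*(Y_s)\to MU_*(Y_s/Y_{s-1})$ is onto.
\end{lemma}

\begin{proof}
By induction and the long exact sequence, it suffices to show that $MU_*(L(s))$ lies in degrees congruent to $s$ mod $2$. By (F1), $K=H^*(L(s);\F_2)$ is an $\cA$-submodule of $\F_2[x_1,\ldots,x_s]$. By (F2), it is free over the exterior algebra $\Lambda$ on the Milnor primitives $Q_0,\ldots,Q_{s-1}$.

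Each $Q_i$ takes a monomial to a sum of monomials having one fewer odd exponent. Hence $Q_0\cdots Q_{s-1}$ kills every monomial that has an even exponent. It kills no element of a $\Lambda$-basis of $K$, so $\F_2\otimes_\Lambda K$ lies in degrees congruent to $s$ mod $2$.

By change of rings, the $E_2$-term of the Adams spectral sequence for $BP_*(L(s))$ is the Ext of $\F_2\otimes_\Lambda K$ over the exterior algebra on $Q_s,Q_{s+1},\ldots$. These operations have odd degree, so they act trivially, and the $E_2$-term lies in stems congruent to $s$ mod $2$. Finally, $MU$ is a wedge of even suspensions of $BP$.
\end{proof}

\begin{lemma}\label{image}
Let $\cM_s$ be the image of $MU_*(Y_s)\to MU_*(H\Z)=\cH$. Then $2^s\cM_s\subset\cZ^s$ for all $s$, and $\cM_1\subset\cZ^1$.
\end{lemma}

\begin{proof}
Let $\cN'\subset\cN\subset\cH$ be $MU_*$-modules. Suppose that $\cN/\cN'$ is a quotient of a sum of shifted copies of the modules $\widetilde{MU}_*(P^{\wedge i})$, $i\ge1$. We claim that
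\begin{equation}\label{step}
2\,\cN\subset\cZ^1\cdot\cN'.
\end{equation}

Let $x\in MU^2(P)$ be the Euler class of the complexified canonical line bundle. For a pointed space $W$, it acts by cap product on $\widetilde{MU}_*(P_+\wedge W)$ and on the quotient $\widetilde{MU}_*(P\wedge W)$. The class $\langle2\rangle(x)$ is the transfer of $1$ along the double cover $S^\infty\to P$. So cap product with it takes values in the image of $\widetilde{MU}_*(S^\infty_+\wedge W)$, and is zero on the quotient.

Given $y\in\cN$, choose an element $w$ of the sum mapping to the class of $y$. Choose $y_j\in\cN$ representing the image of $x^j\cap w$, with $y_0=y$ and $y_j=0$ for large $j$. Then $y_j'=\sum_ia_iy_{i+j}$ lies in $\cN'$. The identity $Z(T)\langle2\rangle(T)=2$ gives $2y=\sum_jz_jy'_j$, which proves \eqref{step}.

By Lemma \ref{even} and (F1), the claim applies to $\cM_{s-1}\subset\cM_s$. As $\cM_0=MU_*$, this proves the first assertion.

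For the second, note that $\RP^\infty_{-2}$ is the Thom spectrum of a complex virtual bundle over $P$. After collapsing the bottom cell, the Thom isomorphism identifies $MU_*(\Sigma\RP_{-1}^\infty)$ with $\widetilde{MU}_{*+1}(P)$, which is nonzero only for even $*$. By the last part of (F1), this module therefore maps onto $\cM_1/2MU_*$. Now \eqref{step} gives $2\cM_1\subset2\cZ^1$, and $\cH$ is torsion-free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{int}]
A fine triangulation of $M$ gives a cover by subcomplexes $A_0,\ldots,A_k$ over which $TM$ is stably trivial. Put $B=A_0\cup\cdots\cup A_s$ and $A=A_{s+1}\cup\cdots\cup A_k$. Each $y_l$ lifts to $MU^*(M,A_{s+l})$, so the product lifts to a class in $MU^q(M,A)=MU^q(B,A\cap B)$, where $q$ is its degree.

Let $n=\dim M$, and let $\xi$ be the stable normal bundle, normalized to have rank zero. The Pontryagin--Thom map, the Thom diagonal and Lemma \ref{lift} give a composite
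$$S^n\to M^\xi\to B^\xi/(A\cap B)^\xi\to B^\xi\wedge\big(B/(A\cap B)\big)\to Y_s\wedge\Sigma^qMU.$$
Its image in $\pi_*(H\Z\wedge MU)$ is $\int y_1\cdots y_t$. This element therefore lies in $\cM_s$, and Lemma \ref{image} applies.
\end{proof}

We fix notation for the rest of the paper. Let $c_i$ be the Chern classes of $TM\otimes\C$, and let $\psi_i$ be the sum of the $i$-th powers of its Chern roots. Let $C_i$ and $\Psi_i$ be the corresponding classes in $MU^{2i}(M)$. Writing $[x^i]f$ for the coefficient of $x^i$ in $f$, we have
\begin{equation}\label{psi}
\beta(\Psi_j)=\sum_{i}\psi_i\,[x^i]\Exp(x)^j\qquad(j\ge1).
\end{equation}

\section{Divisibility of Pontryagin numbers}

We will map $\cH$ to a polynomial ring, where certain coefficients of every element of $\cZ^s$ are highly divisible by $2$. We then show that some of these coefficients of the numbers in Theorem \ref{int} are hardly more divisible than the ordinary characteristic numbers.

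\subsection{A specialization of $\cH$}
Consider the mutually inverse series
$$\varepsilon_u(x)=\frac{e^{2ux}-1}{2u},\qquad \varphi_u(x)=\frac{\log(1+2ux)}{2u}=\sum_{m\ge1}\frac{(-2u)^{m-1}}{m}x^m.$$
Both have coefficients in $\Z_{(2)}[u]$, and $\varphi_u(x)\equiv x+ux^2\pmod 2$. Let $h=s+1$, and define a ring homomorphism $\theta:\cH\to\Z_{(2)}[u_1,\ldots,u_h]$ by
$$\theta(\Exp)=\varepsilon_{u_1}\circ\cdots\circ\varepsilon_{u_h}.$$

\begin{lemma}\label{coef}
For $y\in\cZ^s$, the coefficient of $u_1^{d_1}\cdots u_h^{d_h}$ in $\theta(y)$ has $2$-adic order at least
$$\frac12\min_{1\le i\le h}\Big(d_i-\sum_{j>i}d_j\Big).$$
\end{lemma}

\begin{proof}
For $1\le i\le h$ put
$$\omega_i(c\,u_1^{d_1}\cdots u_h^{d_h})=\nu(c)-\frac12\Big(d_i-\sum_{j>i}d_j\Big).$$
Extend $\omega_i$ to polynomials in the $u_j$, and to power series in further variables, by taking the infimum over all terms. We must write $\theta(y)$ as a sum of polynomials, each of which has $\omega_i\ge0$ for some $i$.

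Let $T_0=T$ and $T_j=\varphi_{u_j}(T_{j-1})$, so that $T_h=\theta(\Log T)$. Since $\nu(m)\le m/2$, we have
\begin{equation}\label{Tj}
\omega_i(T_j)\ge0\ \text{ for }j<i,\qquad \omega_i(T_j)\ge-\tfrac12\ \text{ for }j\ge i.
\end{equation}

First we show that $\omega_i\ge0$ on $\theta(MU_*)$ for every $i$. Let $G$ be the formal group law with logarithm $\varphi_{u_h}\circ\cdots\circ\varphi_{u_{i+1}}$. This logarithm is additive mod $2$, so $G(X,X')\equiv X+X'\pmod2$. The terms of degree $m$ in $G$ have degree $m-1$ in $u_{i+1},\ldots,u_h$. Therefore
$$G(\varphi_{u_i}(x),\varphi_{u_i}(x'))=\varphi_{u_i}(x)+\varphi_{u_i}(x')+\delta,\qquad\omega_i(\delta)\ge\tfrac12 .$$
Applying $\varepsilon_{u_i}$ gives the sum of $x$, $x'$ and $\varepsilon_{u_i}(\delta)$ under the group law $X+X'+2u_iXX'$. This sum has $\omega_i\ge0$, because $\omega_i(\varepsilon_{u_i}(\delta))\ge\frac12$ and $\omega_i(2u_i)=\frac12$. The image of the universal group law is obtained from it by conjugating with the series $T_{i-1}$. That series and its inverse have $\omega_i\geq0$, so the assertion follows.

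Next write $1/\theta(\Exp)(x)=1/x+\sum_{m\ge0}g_mx^m$. Here $g_m\in\Z_{(2)}[u_1,\ldots,u_h]$ is homogeneous of degree $m+1$. Then $\theta(Z(T))=Z_0+Z_1+\cdots+Z_h$, where
$$Z_0=1+2T\sum_{m\ge0}g_m(2T_h)^m,\qquad Z_j=T\Big(\frac1{T_j}-\frac1{T_{j-1}}\Big)\quad(1\le j\le h).$$
By \eqref{Tj} and the bound $\omega_i(g_m)\ge-(m+1)/2$, we have $\omega_i(Z_0)\ge0$ for all $i$. For $j\ge1$, the series $Z_j$ is a sum of $\Z_{(2)}$-multiples of $Tu_j^{m+1}T_{j-1}^m$, so $\omega_i(Z_j)\ge0$ for all $i\ne j$.

Thus $\theta(y)$ is a $\theta(MU_*)$-linear combination of products of $s$ coefficients of the series $Z_0,\ldots,Z_h$. Since $s<h$, each product omits some $Z_i$ with $i\ge1$, and then it has $\omega_i\ge0$.
\end{proof}

\subsection{Homogeneous polynomials}
For $r=(r_1,\ldots,r_t)$ and a multi-index $J=(j_1,\ldots,j_t)$, write
$$(r)_J=\prod_l r_l(r_l-1)\cdots(r_l-j_l+1).$$
These polynomials form a basis of $\Z_{(2)}[r]$. The next lemma says that the expansion of a homogeneous polynomial in this basis has no long gaps.

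\begin{lemma}\label{gap}
Let $Q=\sum q_J(r)_J\in\Z_{(2)}[r]$ be homogeneous of degree $N<2^\ell$ and nonzero mod $2$. Put $w=2\ell+t+4$. If $D\ge1$ is an integer with $(2^t-1)(D+t)\le N$, then there is a $J$ such that
$$D\le N-|J|<D+w\qquad\text{and}\qquad\nu(q_J)\le\ell+1.$$
\end{lemma}

\begin{proof}
Suppose not, and put $e=\ell+2$, so that $w=2e+t$. Then $Q\equiv Q'+Q''\pmod{2^e}$, where $Q'$ collects the terms with $|J|>N-D$, and $Q''$ those with $|J|\le N-D-w$.

The polynomial $(3r)_J/J!$ is integer-valued. So $(3r)_J$ is a combination of the $(r)_K$, $K\le J$, in which the coefficient of $(r)_K$ is an integer multiple of $J!/K!$. Moreover $\nu(J!/K!)\ge(|J|-|K|-t)/2$. It follows that, modulo $2^e$, the polynomial $Q'(3r)$ involves no $(r)_K$ with $|K|\le N-D-w$. On the other hand, $Q''(3r)$ involves only such terms. From $Q(3r)=3^NQ(r)$ we conclude that
$$Q'(3r)\equiv3^NQ'(r)\pmod{2^e}.$$
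For $0\le N'<N$ we have $\nu(3^N-3^{N'})\le\nu(N-N')+2<e$. Hence the homogeneous components of $Q'$ of degree less than $N$ vanish mod $2$. Its component of degree $N$ is $Q$, so $Q\equiv Q'\pmod2$.

Modulo $2$, the polynomial $(r)_J$ vanishes to order at least $(|J|-t)/2$ at every point of $\F_2^t$. Thus $Q$ vanishes to order at least $(N-D+1-t)/2$ at every point, and to order $N$ at the origin. By the Schwartz--Zippel lemma with multiplicities \cite{dkss}, the orders of vanishing of a nonzero polynomial of degree $N$ at the points of $\F_2^t$ have sum at most $2^{t-1}N$. Therefore
$$N+(2^t-1)\frac{N-D+1-t}{2}\le2^{t-1}N.$$
This says $N\le(2^t-1)(D+t-1)$, contrary to the hypothesis.
\end{proof}

By a \emph{functional of degree $N$} we mean a function $b$ on the monomials in $x_1,\ldots,x_t$, with values in $\Z_{(2)}$, that vanishes outside degree $N$. We extend it linearly to power series over any $\Z_{(2)}$-algebra, and put $\nu(b)=\min_I\nu(b(x^I))$. Define functionals $R_db$ of degree $N-d$ by
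$$b\big(f(\varepsilon_u(x_1),\ldots,\varepsilon_u(x_t))\big)=\sum_{d\ge0}u^d\,(R_db)(f).$$

\begin{lemma}\label{op}
Let $b\ne0$ be a functional of degree $N$, and let $\ell$, $w$, $D$ be as in Lemma \ref{gap}. There is a $d$ with $D\le d<D+w$ and
$$\nu(R_db)\le\nu(b)+(t+1)\ell+1.$$
\end{lemma}

\begin{proof}
Put $Q(r)=b(e^{2r_1x_1+\cdots+2r_tx_t})$. Since $e^{2x}=1+2\varepsilon_u(x)$ at $u=1$, we have two expansions
$$Q(r)=\sum_{|I|=N}\frac{2^{|I|}}{I!}\,b(x^I)\,r^I=\sum_J\frac{2^{|J|}}{J!}\,(R_{N-|J|}b)(x^J)\,(r)_J .$$
Let $\alpha(j)$ be the number of ones in the binary expansion of $j$. Then $\nu(2^{|J|}/J!)=\sum_l\alpha(j_l)$ lies between $0$ and $t\ell$. By the first expansion, there is a $c\le\nu(b)+t\ell$ such that $Q/2^c$ has coefficients in $\Z_{(2)}$ and is nonzero mod $2$. Apply Lemma \ref{gap} to $Q/2^c$ and use the second expansion.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
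We may assume that $4$ divides $n$. Put $N=n/2$ and $\ell=\lfloor\log_2n\rfloor$, so $N<2^\ell$. Fix $t$ with $1\le t\le k$, and put $s=k-t$, $h=s+1$ and $w=2\ell+t+4$. Define a functional of degree $N$ by
$$b(x_1^{i_1}\cdots x_t^{i_t})=\langle\psi_{i_1}\cdots\psi_{i_t},[M]\rangle,$$
with the convention $\psi_0=0$. By \eqref{psi} and Theorem \ref{int}, every monomial $f$ satisfies
\begin{equation}\label{inZ}
2^s\,b\big(f(\Exp x_1,\ldots,\Exp x_t)\big)\in\cZ^s.
\end{equation}

Let $X=\lfloor N/2^k\rfloor-w$. We claim that
\begin{equation}\label{nub}
\nu(b)\ge X/2-s-h\big((t+1)\ell+1\big).
\end{equation}
This is clear if $b=0$ or $X\le0$. Otherwise we choose $d_h,d_{h-1},\ldots,d_1$ in this order. Write $\bar d_i=\sum_{j>i}d_j$. To obtain $d_i$, apply Lemma \ref{op} to $R_{d_{i+1}}\cdots R_{d_h}b$, which has degree $N-\bar d_i$, with $D=X+\bar d_i$.

We check that the lemma applies at each step. We have $\bar d_h=0$ and $\bar d_{i-1}\le2\bar d_i+X+w$, so $\bar d_i\le(2^{h-i}-1)(X+w)$. Hence
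$$(2^t-1)(D+t)+\bar d_i\le2^t(X+w+\bar d_i)\le2^{t+h-1}(X+w)\le N,$$
as required.

The resulting functional $b'=R_{d_1}\cdots R_{d_h}b$ satisfies
$$\nu(b')\le\nu(b)+h\big((t+1)\ell+1\big).$$
For a monomial $f$, the number $b'(f)$ is the coefficient of $u_1^{d_1}\cdots u_h^{d_h}$ in the image under $\theta$ of $b(f(\Exp x_1,\ldots,\Exp x_t))$. Since $d_i-\bar d_i\ge X$ for all $i$, Lemma \ref{coef} and \eqref{inZ} give $\nu(b')\ge X/2-s$. This proves \eqref{nub}.

Up to sign, a product of Pontryagin classes is a product of the $c_i$. Newton's formula
\begin{equation}\label{newton}
1+c_1+c_2+\cdots=\exp\Big(\sum_{i\ge1}(-1)^{i-1}\psi_i/i\Big)
\end{equation}
expresses it rationally as an integer combination of the classes
$$\frac{\psi_{i_1}\cdots\psi_{i_t}}{t!\,i_1\cdots i_t}.$$
These vanish for $t>k$, and the denominator has $2$-adic order at most $t\ell-1$. By \eqref{nub} and the inequality $X\ge N/2^k-2\ell-t-5$, each term with $t\le k$ contributes a number of order at least
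$$\frac{N}{2^{k+1}}-\ell(h+1)(t+1)-\frac{t+1}{2}-2h\ \ge\ \frac{N}{2^{k+1}}-(\ell+1)(h+1)(t+1).$$
Since $(h+1)+(t+1)=k+3$ and $\ell+1\le\log_2(2n)$, the bound for Pontryagin numbers follows.

The series $x/\tanh x$ has coefficients in $\Z_{(2)}$, and hence so do the $L$-polynomials. The bound therefore holds for the signature, which has the same parity as the Euler characteristic. \qed

\subsection{Proof of Theorem \ref{sharp}}
Let $n=4m=2N$ and $s=k-1$. The reflection map $P\to SO$ defines an oriented stable bundle over $\Sigma P$. Its Thom spectrum $C$ is the cofiber of a map $P\to S$ that is nonzero on $\pi_1$. Any two such maps differ by a self-equivalence of $P$ \cite{ad2}. So $C$ is equivalent to the cofiber of the reduced transfer $\mathrm{tr}:P\to S$.

We first construct a map $Y_s\to C^{\wedge s}$ of degree $2^s$ on the bottom cell. The diagonal $P_+\to P_+\wedge P_+$, followed by the transfer on the second factor, factors through $S^\infty_+\to P_+$. On $P_+=P\vee S$ the transfer has components $\mathrm{tr}$ and $2$. Hence $(1\wedge\mathrm{tr})\circ\Delta=-2$ as a self-map of $P$, where $\Delta$ is the reduced diagonal.

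So twice the inclusion $P\to P\wedge C$ is null. By (F1), twice the inclusion $L(j)\to L(j)\wedge C$ is null as well. Given a map $Y_{j-1}\to C^{\wedge(j-1)}$, twice its composite into $C^{\wedge j}$ therefore vanishes on $\Sigma^{j-1}L(j)$, and extends over $Y_j$. Induction gives the desired map.

Let $B=S^2\wedge\CP^{N-1}$, and let $\xi$ be the external product of the reduced Hopf bundles. Its Chern character shows that $c_N(\xi)$ generates $H^n(B;\Z)$. Cup products vanish on $B$, so $p_m(\xi)=\pm2c_N(\xi)$.

The spectrum $W=(H\Z/Y_s)\wedge B^\xi$ is connective and has finite homotopy groups. By (F1) and (F2), its mod $2$ cohomology is free over $\cA(s)$. If an $\cA$-module $K$ is free over $\cA(s)$ and vanishes below degree $c$, then $\cA\otimes_{\cA(s)}K$ is free over $\cA$. The kernel of its map onto $K$ is again free over $\cA(s)$, and vanishes below degree $c+2^{s+1}$. Iterating, we find
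$$\operatorname{Ext}_\cA^{a,q}(H^*W,\F_2)=0\quad\text{for }q<2^{k}a.$$
By the Adams spectral sequence, $\pi_n(W)$ is killed by $2^e$, where $e=\lfloor n/(2^k-1)\rfloor+1$.

Consequently $2^e$ times a generator of $H_n(B^\xi)$ lifts to $\pi_n(Y_s\wedge B^\xi)$. Map this lift to $\pi_n(C^{\wedge s}\wedge B^\xi)$. An odd multiple of the result is represented by a manifold $M$ whose stable normal bundle is pulled back from $(\Sigma P)^s\times B$. A product of $k$ suspensions has category at most $k$, so $\tcat(M)\le k$.

The rational Pontryagin classes of $M$ come from $B$, and the image of $[M]$ in $H_n(B)$ is $2^{e+s}$ times an odd multiple of a generator. So all decomposable Pontryagin numbers vanish, and $\nu(p_m[M])=e+k$. The coefficient of $p_m$ in $L_m$ is $2^{2m}(2^{2m-1}-1)|B_{2m}|/(2m)!$, where $B_{2m}$ is the Bernoulli number. It has order $\alpha(m)-1$. Thus
$$\nu(\sigma(M))=\Big\lfloor\frac n{2^k-1}\Big\rfloor+k+\alpha(m),$$
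and $\alpha(m)\le\log_2n$. \qed

\section{Manifolds of category two}

In this section $M$ has odd Euler characteristic and $\tcat(M)\le2$. Its dimension is then $2N$ with $N$ even, and all products of three reduced characteristic classes vanish. We write $c_ic_j[M]$ for the Chern numbers with $i+j=N$ and $i,j\ge1$. They vanish when $i$ is odd, since the odd Chern classes of $TM\otimes\C$ are torsion.

\subsection{The Wu class}

\begin{lemma}\label{wu}
The number $N$ is a power of $2$, and $c_N[M]$ is odd.
\end{lemma}

\begin{proof}
The total Wu class $V$ is the multiplicative class of the series $f=1+g$, where $g=x+x^2+x^4+\cdots$. Modulo decomposable classes, $V_N$ is $w_N$ times $[x^N](xf'/f)$. Since $g^2+g=x$ over $\F_2$, we have $xf'/f=g$. The square of a decomposable class vanishes on $M$, while $V_N^2[M]$ is the Euler characteristic mod $2$. So $N$ is a power of $2$ and $w_N^2[M]\ne0$. Finally, $c_N\equiv w_N^2\pmod 2$.
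\end{proof}

To prove Theorem \ref{two}, we assume from now on that $N\ge16$ and derive a contradiction.

\subsection{Products of two Chern classes}
Put
$$\gamma_{a,i}=[x^{i-1}]\big(\Exp(x)^{a-1}\Exp'(x)\big).$$
Modulo decomposable classes, $\psi_i\equiv(-1)^{i-1}ic_i$ and $\Psi_a\equiv(-1)^{a-1}aC_a$. So \eqref{psi} gives
\begin{equation}\label{CC}
\int C_aC_b=(-1)^{a+b}\sum_{i+j=N}\gamma_{a,i}\,\gamma_{b,j}\,c_ic_j[M].
\end{equation}
By Theorem \ref{int}, this element lies in $MU_*$.

\begin{lemma}\label{four}
Every number $c_ic_j[M]$ is divisible by $4$.
\end{lemma}

\begin{proof}
The specialization $\Exp(x)=e^x-1$ maps $MU_*$ into $\Z_{(2)}$. For any integer $r$ we have $e^{rx}=\sum_{a\ge1}\binom{r-1}{a-1}(e^x-1)^{a-1}e^x$. Hence \eqref{CC} shows that the polynomial
$$F(r,r')=\sum_{i+j=N}c_ic_j[M]\,\frac{r^{i-1}\,r'^{\,j-1}}{(i-1)!\,(j-1)!}$$
takes values in $\Z_{(2)}$ on $\Z^2$. We may assume $F\neq0$. Choose $e$ so that $G=2^eF$ has coefficients in $\Z_{(2)}$ and is nonzero mod $2$. All values of $G$ on $\Z^2$ have order at least $e$.

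Let $\mu$ be the multiplicity in $G\bmod2$ of one of the linear forms $r$, $r'$, $r+r'$. After an integral change of variables, the form is $r$, and the coefficient of $r^\mu$ in $G(r,1)$ is odd. The $\mu$-th finite difference of $z\mapsto G(2z,1)$ at $0$ is then $2^\mu\mu!$ times a unit. Therefore
\begin{equation}\label{mu}
e\le2\mu-\alpha(\mu).
\end{equation}

$\bullet$ \emph{Case} $N\ge32$. One of the three forms has $\mu\le(N-2)/3$. Also $\alpha(i-1)$ and $\alpha(j-1)$ are at most $\log_2N-1$. So
$$\nu(c_ic_j[M])\ge\nu\big((i-1)!\,(j-1)!\big)-e\ge\frac{N-2}{3}-2\log_2N+2\ge2.$$

$\bullet$ \emph{Case} $N=16$. Here $\nu((i-1)!\,(j-1)!)\ge8$, so it is enough to show $e\le6$. Suppose $e\ge7$. By \eqref{mu}, all three multiplicities are at least $4$. The polynomial $G$ has degree $14$ and is odd in each variable. So $r$ and $r'$ have multiplicity $5$, and $r+r'$ has multiplicity $4$.

Since $G$ is also symmetric, we can write
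$$G(r,1)=r^7q\big((r-r^{-1})^2\big),\qquad q\in\Z_{(2)}[y].$$
Modulo $2$, the function $(r-r^{-1})^2$ has a zero of order $4$ at $r=1$. Thus the linear coefficient of $q$ is odd, and $q(64/9)-q(0)$ has order exactly $6$. But this difference equals $3^{-7}G(3,1)-G(1,1)$, which has order at least $e$. This is a contradiction.
\end{proof}

Since triple products vanish, \eqref{newton} gives
\begin{equation}\label{kappa}
\kappa:=\frac{\psi_N[M]}{N}=-c_N[M]+\frac12\sum_{i+j=N}c_ic_j[M].
\end{equation}
By Lemmas \ref{wu} and \ref{four}, $\kappa$ is an odd integer.

\subsection{A $2$-adic congruence on $\cZ^1$}
Lemma \ref{coef} is too weak in low dimensions, so we replace it by a finer computation. Define $\rho:\cH\to\Q[v_1,v_2]$ by $\rho(\Log x)=\sum m_ix^{2^i}$, where
$$m_0=1,\qquad 2m_1=v_1,\qquad 2m_i=m_{i-1}v_1^{2^{i-1}}+m_{i-2}v_2^{2^{i-2}}\quad(i\ge2).$$
These are Hazewinkel's formulas, so $\rho(MU_*)\subset\Z_{(2)}[v_1,v_2]$; see \cite[Appendix A2]{ra}. If $v_1$ and $v_2$ have weights $1$ and $3$, then $\rho(\cH_{2w})$ has weight $w$. Let $\eta(f)$ be the value of $\rho(f)$ at $v_1=0$, $v_2=1$. We write $\Z_2$ for the $2$-adic integers.

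\begin{lemma}\label{lambda}
Let $d\ge4$ be a power of $2$. There is an additive map $\lambda:\cH_{6d}\to\Z_2$ such that

\textup{(i)} $\lambda(f)\equiv0\pmod{2^d}$ for $f\in\cZ^1\cap\cH_{6d}$;

\textup{(ii)} $\lambda(f)\equiv2^d\eta(f)\pmod{2^{d+1}}$ for $f\in MU_{6d}$; and

\textup{(iii)} $\lambda\big([x^{4d}]\Exp(x)^d\big)\equiv2\pmod4$.
\end{lemma}

\begin{proof}
For $f\in\cH_{2w}$, let $\bar f\in\Q[\tau]$ be the value of $\rho(f)$ at $v_1=1$, $v_2=\tau/4$. It has degree at most $w/3$. Put $f^\sharp=2^w\bar f$. The ring homomorphism $f\mapsto f^\sharp$ takes $\Log x$ to $\sum\mu_ix^{2^i}$, where
$$\mu_0=\mu_1=1,\qquad\mu_i=2^{2^{i-1}-1}\mu_{i-1}+2^{2^{i-2}-1}\tau^{2^{i-2}}\mu_{i-2}.$$
So it takes values in $\Z_{(2)}[\tau]$. We have $\mu_2=\tau+2$ and $\mu_3=2\tau^2+8\tau+16$. The remaining $\mu_i$ are divisible by $8$ and tend to zero $2$-adically.

Let $\cO=\Z_2[[\tau/4]]$. It contains $\bar f$ for all $f\in MU_*$. The image of $\langle2\rangle(T)$ in $\cO[[T]]$ begins $2-T+\cdots$. By Weierstrass preparation, it equals $(T+2A)U(T)$ for units $A\in\cO$ and $U\in\cO[[T]]$. The point $-2A$ is a $2$-torsion point of the formal group, so its logarithm is zero. This means that $\sum\mu_i(-A)^{2^i}=0$, or
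\begin{equation}\label{A}
A=1-\mu_2A^3-\mu_3A^7-\cdots.
\end{equation}
The right side is a contraction on $\cO$ and on its subring $\Z_2[[\tau]]$, for the topologies of their maximal ideals. Hence $A=\sum A_i\tau^i$ with $A_i\in\Z_2$. Define
$$\lambda(f)=[\tau^d](Af^\sharp)=8^d\,[\tau^d](A\bar f).$$

(i) From $(T+2A)\bar Z(T)=2/U(T)$ we get $A\bar z_j\equiv-\frac12\bar z_{j-1}$ modulo $\cO$, where $z_{-1}=0$. Let $f=\sum g_jz_j$ with $g_j\in MU_{6d-2j}$. Then $A\bar f\equiv-\frac12\sum\bar g_j\bar z_{j-1}$ modulo $\cO$. The last sum has weight $3d-1$, so it has no term in $\tau^d$. Thus $[\tau^d](A\bar f)\in4^{-d}\Z_2$.

(ii) Here $\bar f=\sum_{i\le d}f_i(\tau/4)^i$ with $f_i\in\Z_{(2)}$ and $f_d=\eta(f)$. So $\lambda(f)=\sum_i2^{3d-2i}f_iA_{d-i}$, and $A_0$ is odd.

(iii) Modulo $2$, the series $\Log^\sharp$ is additive, so its inverse has the form $\sum\zeta_ix^{2^i}$. Comparing coefficients gives $\zeta_1=1$ and $\zeta_2=1+\tau$. Raise $\Exp^\sharp$ to the power $d/2$ modulo $2$, and then square modulo $4$. Since $8$ is not a sum of two distinct powers of $2$, we obtain
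$$\big([x^{4d}]\Exp(x)^d\big)^\sharp\equiv(1+\tau)^d\equiv1+2\tau^{d/2}+\tau^d\pmod4.$$

It remains to compute $A$ modulo $4$. The solution of $E=1-\tau E^3$ is
$$E=\sum_{i\geq0}E_i\tau^i,\qquad E_i=\frac{(-1)^i}{2i+1}\binom{3i}{i}.$$
Modulo $4$, equation \eqref{A} reads $A+(\tau+2)A^3+2\tau^2A^7\equiv1$, and it has a unique solution. Substituting $E+2E^2$ into the left side gives
$$1+2(E^2+\tau E^4+E^3+\tau^2E^7).$$
The bracket vanishes mod $2$, because $\tau E^3\equiv1+E$. So $A\equiv E+2E^2\pmod4$, and in particular $A_0\equiv3$.

Let $i\ge2$ be a power of $2$. Then $(1+x)^{3i}\equiv(1+x^{i/2})^6\pmod 4$, so $E_i\equiv\binom62\equiv3$. Also $E_1=-1$. Hence $A_i\equiv E_i+2E_{i/2}\equiv1\pmod4$. The value of $\lambda$ in (iii) is therefore congruent to
$$A_d+2A_{d/2}+A_0\equiv1+2+3\equiv2\pmod4.\qedhere$$
\end{proof}

\subsection{Dimension 32 and above}
\begin{proof}[Proof of Theorem \ref{two}]
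Put $d=N/4\ge4$. Triple products vanish, so Newton's formula in $MU^*(M)$ reads
$$\Psi_d=-d\,C_d+\frac d2\sum_{0<a<d}C_aC_{d-a}.$$
By \eqref{psi} and \eqref{kappa}, we have $\int\Psi_d=4d\kappa\,[x^{4d}]\Exp(x)^d$. Dividing by $d$,
$$4\kappa\,[x^{4d}]\Exp(x)^d=-\int C_d+\sum_{0<a<d/2}\int C_aC_{d-a}+\frac12\int C_{d/2}^2 .$$
By Theorem \ref{int}, the first integral on the right lies in $\cZ^1$, and the others lie in $MU_*$. Apply $\lambda$ and reduce modulo $16$. Since $\kappa$ is odd, Lemma \ref{lambda} gives
$$8\equiv2^{d-1}\,\eta\Big(\int C_{d/2}^2\Big)\pmod{16}.$$
This is impossible for $d\ge8$.

In dimension $32$ we have $d=4$, and the congruence says that $\eta(\int C_2^2)$ is odd. Now $\eta(\Log x)=x+x^4/2+O(x^{16})$. By Lagrange inversion,
$$\eta(\gamma_{2,i})=[x^{i-2}](1+x^3/2)^{-i}\qquad(i\le15).$$
For even $i$ this is nonzero only when $i=2,8,14$, with values $1$, $9$ and $595/4$. So \eqref{CC} gives
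$$\eta\Big(\int C_2^2\Big)=81\,c_8^2[M]+\frac{595}{2}\,c_2c_{14}[M].$$
This is even by Lemma \ref{four}, a contradiction.

Hence $N\in\{2,4,8\}$. The three classical planes realize these dimensions.
\end{proof}

\begin{remark}
We do not settle whether smooth rational projective planes exist in infinitely many dimensions, a question that \cite{ks} reduces to the arithmetic of Bernoulli numerators. Theorem \ref{main} shows that the category would have to be unbounded along any such family. Our proofs use both the orientation and the tangent vector bundle, so they do not cover non-orientable or topological manifolds. Finally, Theorem \ref{sharp} with $k=\lceil\log_2n\rceil$ gives signatures of $2$-adic order $O(\log n)$. We do not know whether an odd signature can be reached with $O(\log n)$ open sets for infinitely many $n$.
\end{remark}

\end{document}
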